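\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Fb}{\mathbb{F}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Tb}{\mathbb{T}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\ssm}{\smallsetminus}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1}}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\Int}{int}

\title{Expansive diffeomorphisms of closed balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
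\maketitle

\begin{abstract}
We construct expansive diffeomorphisms of the closed $n$-ball for infinitely many $n$. This answers a question asked by Gottschalk in 1958. It follows that every finite complex is homotopy equivalent to a compact polyhedron that carries an expansive homeomorphism.
\end{abstract}

\section{Introduction}

A homeomorphism $F$ of a compact metric space is \emph{expansive} if there is a $\delta>0$ such that any two distinct points are moved more than $\delta$ apart by some iterate $F^i$, $i\in\Zb$. Gottschalk \cite{Go} asked whether an $n$-cell can carry an expansive homeomorphism; see also \cite{JU}. For the closed ball $B^n$ the answer is no when $n=1$ (Bryant \cite{Br}) and when $n=2$ (Jakobsen--Utz \cite{JU}). It is also no when $n=3$, because $S^2$ carries none (Hiraide \cite{H}, Lewowicz \cite{L}). Our main result is that in general the answer is yes.

\begin{theorem}\label{thm:main}
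There is an integer $n_0\geq 1$ such that, for every positive multiple $n$ of $n_0$, the closed ball $B^n$ has a $C^\infty$ diffeomorphism $F$ (constructed in \S\ref{sec:ball}) with the following properties.
\begin{enumerate}
\item Every nonzero $v\in TB^n$, boundary points included, satisfies $\sup_{i\in\Zb}|DF^iv|=\infty$.
\item $F$ is expansive, and so is every diffeomorphism of $B^n$ that is $C^1$-close to $F$.
\item $F$ has at least two fixed points.
\end{enumerate}
\end{theorem}

\begin{remarks}\
\begin{enumerate}
\item On a closed manifold, Property 1 is Ma\~n\'e's definition of a \emph{quasi-Anosov} diffeomorphism, and he showed that it implies Property 2 \cite{Ma}.
\item The dimensions are very large. The proof gives $n_0=2^{441}$, and we have not tried to lower this.
\item Theorem \ref{thm:main} contradicts the claim of the preprint \cite{K} that no $B^n$ has an expansive homeomorphism. The inductive step there infers non-expansiveness on $S^n$ from non-expansiveness on $B^n$.
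\end{enumerate}
\end{remarks}

The construction has features in common with one of Farb and Looijenga \cite{FL}. To transplant a linear map of a torus to a simply connected manifold, they pass to a real oriented blow-up, add a collar, deform the map along the collar, and collapse circles at the end of it. They also divide by an involution, and they observe that this can hide part of the entropy from homology.

We apply similar operations to expanding linear maps. The involutions, which here produce Klein bottles, hide the top-dimensional growth, and this allows the map to become null-homotopic. The collars of \cite{FL} are foliated by invariant spheres and so are far from expansive. Ours carry a horseshoe instead, and they copy the coordinates of each escaping point into directions that are expanded from then on. The outcome is an attractor in $\Rb^m$ whose main stable bundle has rank independent of $m$ (Proposition \ref{prop:plug}).

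\para{The Euler characteristic.}
We place one such attractor and one such repeller on $\partial B^n$, and we remove the tangencies between them by convex integration. This step calls for many independent vector fields tangent to the boundary. Since $\chi(B^n)=1$, there is not even one. This difficulty does not arise on the boundary sphere. We overcome it by inserting a saddle of index $n/2$ in the interior, twisted by Clifford multiplication, at which all the vector fields are allowed to vanish.

\para{Homotopy types.}
Theorem \ref{thm:main} shows that expansiveness places no restriction on the homotopy type of a polyhedron.

\begin{corollary}
Every finite simplicial complex $K$ is homotopy equivalent to a compact polyhedron that has an expansive homeomorphism homotopic to the identity.
\end{corollary}

\begin{proof}
Let $K$ have vertices $1,\dots,m$. It is homeomorphic to the union, over its pairs of nonempty faces $\sigma\subseteq\tau$, of the cubes
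\[
\{x\in[0,1]^m : x_i=1 \text{ for } i\in\sigma,\ x_i=0 \text{ for } i\notin\tau\}.
\]
In this formula replace $([0,1],0,1)$ by $B^n$ and two fixed points of $F$. The two triples are homotopy equivalent, so the two unions are as well. The new union is invariant under the expansive map $F\times\dots\times F$, and also under the linear homotopy from that map to the identity.
\end{proof}

\para{Which dimensions occur?}
Our method uses vector fields on $\partial B^n$, so it says nothing about odd $n$.

\begin{question}
Does $B^n$ have an expansive homeomorphism for every large $n$? What is the least $n\geq1$ for which it has one?
\end{question}

\para{Relation with other work.}
The closest earlier construction is that of Franks and Robinson \cite{FR}. They glued an attractor to a repeller without tangencies and so obtained a quasi-Anosov diffeomorphism of $\Tb^3\#\Tb^3$. Quasi-Anosov diffeomorphisms of closed $3$-manifolds are classified in \cite{FRH}. The need for a non-orientable attractor is suggested by the homology classes of Ruelle and Sullivan \cite{RS}. The horseshoe, and the device of making a map injective by adding contracted coordinates, go back to Smale \cite{Sm}. Lemma \ref{lem:uniform} is a standard argument (compare \cite{Ma,SS}), and \S\ref{subsec:convex} is an application of Gromov's convex integration \cite{Gr}.

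\section{Constructing the attractor}\label{sec:attractor}

In this section we construct the diffeomorphism of $\Rb^m$ from which $F$ will be assembled. We write $\Tb=\Rb/\Zb$. We often use that the Stiefel manifold $V_{m,q}$ of $q$-frames in $\Rb^m$ is $(m-q-1)$-connected.

\subsection{Quasi-hyperbolic maps}

Let $g:X\to X$ be a smooth map, not necessarily invertible. A \emph{full orbit} is a sequence $(x_i)_{i\in\Zb}$ with $g(x_i)=x_{i+1}$. ``Bounded'' will mean relatively compact.

\begin{definition}
The map $g$ is \emph{quasi-hyperbolic} if
\begin{enumerate}
\item every forward orbit enters a fixed compact set $K$ with $g(K)\subset\Int K$, and
\item $Dg:TX\to TX$ has no bounded full orbit outside the zero section.
\end{enumerate}
We then put $\Lambda(g)=\bigcap_i g^i(K)$, and we let $E^s\subset TX$ be the set of vectors with bounded forward orbit. For a diffeomorphism, $E^u$ is the set of vectors with bounded backward orbit.
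\end{definition}

\begin{lemma}\label{lem:uniform}
Let $K\subset X$ be compact, and suppose that $Dg$ has no nonzero bounded full orbit over $K$. Then there are constants $M$ and $C$ such that the following hold for every $g'$ that is $C^1$-close to $g$ on $K$.
\begin{enumerate}
\item Every segment $v_{-M},\dots,v_M$ of a $Dg'$-orbit over $K$ satisfies $|v_0|\le\frac12\max|v_i|$. In particular, $Dg'$ has no nonzero bounded full orbit over $K$.
\item Every bounded forward $Dg'$-orbit over $K$ satisfies $|v_i|\le C|v_0|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that for every $M$ the map $Dg$ had a segment with $|v_0|=1$ and all $|v_i|\le3$. A limit of these would be a nonzero bounded full orbit. So (1) holds for $g$ with the constant $\frac13$, and by compactness it holds for nearby maps with $\frac12$. By (1), the supremum of a bounded forward orbit is attained among its first $M$ terms. This gives (2).
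\end{proof}

A \emph{field} is a closed subset of $TX$ that meets each fibre in a linear subspace. Its dimension is upper semicontinuous. By (2), the set $E^s$ of a quasi-hyperbolic map is a field. A frame, or more generally a linear map into $T_xX$, \emph{avoids} a subspace if it is injective modulo that subspace.

\begin{definition}
A \emph{$q$-framing} of $g$ over a forward invariant set is a continuous $q$-frame field $U$ on that set that avoids $E^s$, together with a homotopy from $Dg\circ U$ to $U\circ g$ through frames that avoid $E^s$. If no set is named, the set is $\Lambda(g)$.
\end{definition}

Iterates and products of framed quasi-hyperbolic maps are again such maps, and the ranks of the framings add under products. A framing extends to a neighborhood of $\Lambda(g)$, because avoiding a field is an open condition. It also survives $C^1$-small perturbations of $g$ on $K$. Indeed, as $g'\to g$ the sets $\Lambda(g')$ accumulate only in $\Lambda(g)$, and by (2) the fields $E^s(g')$ accumulate only in $E^s(g)$.

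\subsection{Adding collars and collapsing circles}\label{subsec:collar}

Let $\phi:W\to W$ be quasi-hyperbolic with bounded image. Suppose that there are a closed $k$-dimensional submanifold $Y\subset W$, an open neighborhood $W_0$ of $Y$, and a submersive retraction $\pi:W_0\to Y$, such that $\phi=g_Y\circ\pi$ on $W_0$ for an expanding map $g_Y$ of $Y$. Then $E^s=\ker d\pi$ on $W_0$.

\begin{definition}
A \emph{tube} is an open subset of $W_0$ with coordinates $(\theta,\tau,u)\in\Tb\times T\times B$. Here $T$ is a torus, $B$ is a Euclidean ball about $0$, and $u=(y,u',u'',u''')$ with $y\in\Rb^d$ and $u',u''\in\Rb\times\Cb\times\Rb^d$. We require that $d\tau$, $du'$ and $du''$ vanish on $\ker d\pi$, and that for small $u$
\[
\phi(\theta,\tau,u)=(\mu\theta,\,L\tau,\,\psi(\theta,\tau,u)).
\]
In this formula $\mu\ge2$ is an integer, $L$ is an expanding endomorphism, $\psi(\theta,\tau,0)=0$, and $\psi$ multiplies $u'$ and $u''$ by a nonzero constant. We allow $d=0$ and $\dim T=0$.
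\end{definition}

Suppose we are given tubes numbered $j=1,\dots,l$, which may overlap. Suppose that each comes with a quasi-hyperbolic map $\beta:\Rb^d\to\Rb^d$ with bounded image.

\para{The manifold.}
Let $X_0=W\times(5,\infty)\times\Rb$, and call its last two coordinates $\rho$ and $v$. Put $I_j=(j-\frac13,j+\frac13)$, and let $B_\delta\subset B$ be the ball of small radius $\delta$. Over the part of the $j$-th tube where $u\in B_\delta$ and $v\in I_j$, add the collar $0\le\rho\le5$ and collapse the $\theta$-circles at $\rho=0$. In other words, we regard $(\rho,\theta)$ as coordinates on the real oriented blow-up of $\Cb$ at $0$, and we glue in the \emph{handle}
\[
\Cb\times T\times B_\delta\times I_j,\qquad z=\rho e^{2\pi\sqrt{-1}\,\theta},
\]
along $|z|>5$. Call the resulting manifold $X=X(\delta)$.

\para{The map.}
For each handle, let $\Delta$ be a union of $\mu$ disjoint closed discs in $\{|z|<1\}$. Choose a smooth $H:\Cb\to\Cb$ such that:
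\begin{itemize}
\item $H$ maps each disc of $\Delta$ onto $\{|z|\le3\}$ by a homothety of positive ratio, and $|H|>3$ off $\Delta$;
\item for $|z|\ge1$ we have $\arg H(z)=\mu\arg z$ and $|H(z)|\ge4$;
\item for $|z|\ge5$ we have $|H(z)|=|z|$.
\end{itemize}
This is possible because the winding numbers agree. Choose smooth functions $\chi,\kappa_1,\kappa_2:\Cb\to[0,1]$ as follows. The function $\chi$ is $0$ for $|z|\le1$ and $1$ for $|z|\ge2$. The function $\kappa_1$ is positive exactly on $\{|z|<2\}\ssm\Delta$. The function $\kappa_2$ is positive for $2\le|z|\le3$ and is supported in $1<|z|<4$.

Let $G_0=\phi\times\mathrm{id}$ on $X_0$. On the handle let $G_0(z,\tau,u,v)=(H(z),L\tau,u^*,v)$, where
\begin{equation}\label{eq:collar}
u^*=\chi\,\psi(\theta,\tau,u)+(1-\chi)\big(\beta(y),0,0,0\big)
+\varepsilon\big(0,\ \kappa_1\cdot(1,z,y),\ \kappa_2\cdot(1,z,y),\ 0\big).
\end{equation}
The two formulas agree for $|z|>5$. The map $G_0$ takes values in $X(\delta')$ for some $\delta'$ larger than $\delta$.

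Next let $\omega$ be a smooth map that changes only $\rho$ and $v$, with new values that depend only on $\rho$ and on the handle. The new $\rho$ equals $\rho$ if $\rho\le3$, exceeds $3$ if $\rho>3$, and equals $6$ if $\rho\ge4$. The new $v$ equals $j$ on the part $\rho\le4$ of the $j$-th handle, and equals $0$ if $\rho\ge5$. Put
\[
G=\omega\circ G_0 .
\]
We first take $\delta$ small. We then conjugate each $\beta$ by a homothety so that its image has norm less than $\delta/4$. Finally we take $\varepsilon>0$ small. Points with $|z|\ge1$ are mapped into $X_0$, and points with $|z|\le1$ have $|u^*|<\delta/2$. So $G$ maps $X$ to itself with bounded image.

\begin{lemma}\label{lem:collar}
The map $G:X\to X$ is quasi-hyperbolic.

Suppose further that $\alpha:W\to\Tb^q$ is a submersion with $\alpha\circ\phi=\mu_0\alpha$ for an integer $\mu_0\ge2$. Suppose that in each tube $\alpha$ is independent of $u''$ and one of the following holds:
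\begin{enumerate}
\item[(a)] $\alpha$ is a function of $\tau$ alone;
\item[(b)] $3+d+\dim T+q\le k$, and either $q=1$ or $\beta$ has a $q$-framing.
\end{enumerate}
Then $G$ has a $q$-framing.
\end{lemma}

\begin{proof}
In the $j$-th handle let $Z=\{|z|\le3,\ u=(y,0,0,0),\ v=j\}$, with coordinates $(z,\tau,y)$. The only points that $G$ maps to the part $|z|\le3$ of this handle are the points of the same handle with $z\in\Delta$. At those points $G$ agrees to first order with the map into $Z$ given by
\begin{equation}\label{eq:core}
(z,\tau,u,v)\mapsto(H(z),L\tau,\beta(y)).
\end{equation}

We claim that $TZ\cap E^s=0$ at each point of $Z$ with $z\notin\Delta$. Suppose first that $|z|<2$. After $i=1$ or $2$ steps the point lies in $X_0$, over the tube. As functions on $Z$, the coordinates $\tau$ and $u'$ of this image are $L^i\tau$ and a nonzero constant times $\kappa_1(z)(1,z,y)$. Since $\kappa_1(z)>0$, these functions define an immersion. Their differentials vanish on $E^s$, which gives the claim. If $2\le|z|\le3$, argue in the same way with one step, $u''$ and $\kappa_2$.

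Now let $(v_i)$ be a bounded full orbit of $DG$. If its base orbit never meets a set $\{|z|\le3\}$, then it lies in $X_0$. There $G=\phi\times\mathrm{const}$, so all $v_i$ vanish. Otherwise the base orbit lies in some $Z$, with $v_i\in TZ$, either for all $i$ or up to a last time $i_0$. In the second case $v_{i_0}=0$ by the claim. In both cases the $z$- and $\tau$-components of the $v_i$ vanish, because \eqref{eq:core} expands them. The $y$-components, continued by zero after $i_0$, form a bounded full orbit of $D\beta$, so they vanish too. Thus $G$ is quasi-hyperbolic. The same argument in forward time gives
\begin{equation}\label{eq:stableZ}
TZ\cap E^s\subset 0\oplus0\oplus E^s(\beta).
\end{equation}

We turn to the framing. Let $O$ be obtained from $X$ by deleting the part $|z|<3$ of each handle of type (b). Then $G(O)\subset O$, and $\alpha$ extends to a submersion on $O$ with $\alpha\circ G=\mu_0\alpha$. So $d\alpha$ vanishes on $E^s$. Any $U$ with $d\alpha\circ U=\mathrm{id}$, together with the linear homotopy, is therefore a framing over $O$.

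The rest of $\Lambda(G)$ lies in the compact sets $Z'=\{x\in Z: y\in\Lambda(\beta)\}$ of the handles of type (b). Each has dimension at most $k-q-1$. Let $O'$ be the union of the part $|z|\ge2$ of the handle and the part of $X_0$ over $W_0$. For small $\varepsilon$ the map $\pi\circ G:O'\to Y$ is a submersion, and $E^s$ is the kernel of its differential. So over $O'$ the frames avoiding $E^s$ form a bundle with fibre homotopy equivalent to $V_{k,q}$. Sections of pullbacks of this bundle extend from closed subsets of compact spaces of dimension at most $k-q$. We use this three times.

Let $U_Z$ be the framing of $\beta$, or $\partial/\partial\operatorname{Re}z$ if $q=1$. It avoids $E^s$ on $Z'$ by \eqref{eq:stableZ}. First, extend $U$ over $Z'$ so that $U=U_Z$ for $|z|\le2$. Second, choose a homotopy from $U_Z$ to $U$ on $Z'$ that is constant for $|z|\le2$. For $z\in\Delta$, formula \eqref{eq:core} gives a homotopy from $DG\circ U_Z$ to $U_Z\circ G$, and we continue it to $U\circ G$ by the homotopy just chosen. For $|z|=3$ the homotopy is already given. Third, extend the homotopy over the remaining points of $Z'$, all of which $G$ maps into $O'$.
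\end{proof}

We also record the topology. The manifold $X$ is homotopy equivalent to $W$ with a copy of $D^2\times T$ attached along the core $\Tb\times T\times\{0\}$ of each tube. The map $G$ acts on $X_0\simeq W$ as $\phi$. It acts on each summand of $H_{*+2}(X,X_0)=\bigoplus H_*(T)$ as $\mu L_*$.

\subsection{The construction of the attractor}

\begin{proposition}\label{prop:plug}
Let $s=144$. For every $q\geq 1$ and every $m\ge160q+168$ there is a diffeomorphism $g$ of $\Rb^m$ with the following properties.
\begin{enumerate}
\item There is an isotopy $g_t$ from $g_0=g$ to $g_1(x)=x/2$ such that $g_t(x)=x/2$ outside a fixed compact set.
\item $g$ is quasi-hyperbolic and has a $q$-framing.
\item There is a nonempty open cone on which, outside a compact set, $E^s$ is a subbundle of rank $s$.
\end{enumerate}
\end{proposition}

The proof has four steps. The first two each use Lemma \ref{lem:collar}.

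\para{Step 1 (The involutions):}
Let $W$ be the quotient of $\Tb^6\times\Rb^6\times\Tb^6\times\Tb^6$, with coordinates $(a,c,t,b)$, by the six involutions
\[
(a_i,c_i,t_i)\mapsto(-a_i,-c_i,t_i+\tfrac12).
\]
Let $\phi(a,c,t,b)=(4a,0,3t,2b)$. The submanifold $Y=\{c=0\}$ is the product of six Klein bottles and $\Tb^6$, so $k=18$. For each $1\le i\le6$ we take two tubes, both with $d=0$.
\begin{itemize}
\item The \emph{$t$-tube} has core $\{a=c=b=0,\ t_h=0\text{ for }h>i\}$. Its coordinates are $\theta=2t_i$, $\tau=(2t_1,\dots,2t_{i-1})$ and $(u',u'')=b$. The coordinate $u'''$ consists of the $t_h$ with $h>i$ and the six functions $(a_h+\sqrt{-1}\,c_h)e^{2\pi\sqrt{-1}\,t_h}$. Here $\mu=3$.
\item The \emph{$b$-tube} has core $\{a=a_0,\ c=0,\ b_h=0\text{ for }h>i\}$, where $a_0=(\frac13,\dots,\frac13)$. Its coordinates are $\theta=b_i$, $\tau=(t,b_1,\dots,b_{i-1})$, $(u',u'')=a-a_0$ and $u'''=(c,b_{i+1},\dots,b_6)$. Here $\mu=2$.
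\end{itemize}
Lemma \ref{lem:collar} applies with $\alpha=2t_1$ and all tubes of type (b), since $\dim T\le11$. We obtain a quasi-hyperbolic map $G$ of a $26$-manifold $X$, with a $1$-framing.

\begin{lemma}
Some iterate of $G$ is null-homotopic.
\end{lemma}

\begin{proof}
The handles kill the $t$- and $b$-loops. So $\pi_1X$ is generated by the $a$-loops, and their squares are now trivial. As $G$ raises them to the fourth power, it is trivial on $\pi_1X$.

Consider $\partial:H_{*+1}(X,X_0;\Fb_p)\to\widetilde H_*(Y;\Fb_p)$ for a prime $p$. If $p$ is odd, the projection of $Y$ to the $12$-torus with coordinates $2t_1,\dots,2t_6,b_1,\dots,b_6$ is a homology isomorphism. Up to signs and powers of $2$, the map $\partial$ sends the coordinate subtori of each $T$ to those coordinate subtori of the $12$-torus whose last coordinate is $\theta$. Hence $\partial$ is an isomorphism, and $\widetilde H_*(X;\Fb_p)=0$.

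If $p=2$, then $G_*$ acts on $H_*(Y)$ as the projection onto the homology of the torus $Y'=\{a=b=0\}$. It is zero on the summands of the $b$-handles and the identity on those of the $t$-handles, and $\partial$ maps the latter isomorphically onto $\widetilde H_*(Y')$. Passing to the part on which $G_*$ is invertible preserves exact sequences. So $G_*$ is nilpotent on $\widetilde H_*(X;\Fb_2)$.

Since $X$ has the homotopy type of a finite complex, $G$ is therefore nilpotent on reduced integral homology, and hence on reduced cohomology with any constant coefficients. Now $G$ lifts to the universal cover. Suppose that an iterate lifts to the $(i-1)$-connected cover of $X$. The obstruction to lifting it further lies in $H^i(X;\pi_iX)$, and it vanishes after we precompose with another iterate. So some iterate lifts to the $26$-connected cover, and that iterate is null-homotopic.
\end{proof}

Embed $X$ in $\Rb^{53}$, with tubular retraction $\pi_X$. By the lemma there are an $N$ and a smooth map $\beta':\Rb^{53}\to X$, constant outside a compact set, that equals $G^{N-1}\circ\pi_X$ near $\overline{G(X)}$. Put
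\[
\beta_0=G\circ\beta':\Rb^{53}\to\Rb^{53}.
\]
The full orbits of $D\beta_0$ are those of $DG^N$. So $\beta_0$ is quasi-hyperbolic, with bounded image and a $1$-framing. Near $Y=Y\times\{(6,0)\}$ it is a submersive retraction onto $Y$ followed by $g_Y^N$.

\para{Step 2 (More expanding directions):}
Let $r=m-162$, so that $r\ge160q+6$. We apply \S\ref{subsec:collar} again, now to
\[
W=\Rb^{53}\times\Tb^r,\qquad \phi(x,\theta_1,\dots,\theta_r)=(\beta_0(x),2\theta_1,\dots,2\theta_r).
\]
The role of $Y$ is played by $Y\times\Tb^r$, so $k=r+18$. Near the fixed point $0\in Y$, take as coordinates on $\Rb^{53}$ the pullbacks of $a,t,b$ under the retraction, together with coordinates that vanish on $Y$. In these coordinates $\beta_0$ is linear and diagonal.

For $1\le j\le r$, the $j$-th tube has $\theta=\theta_j$, $\tau=(\theta_1,\dots,\theta_{j-1})$ and $u=(\theta_{j+1},\dots,\theta_r,x)$. The coordinate $u$ is divided up as follows.
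\begin{itemize}
\item If $j>q$, then $d=0$, and $(u',u'')$ consists of the six $b$-coordinates of $x$.
\item If $j\le q$, then $d=53q$ and $y=(\theta_{q+1},\dots,\theta_{q+d})$. The pair $(u',u'')$ consists of the next $2d+6$ angles, and $\beta$ is the product of $q$ copies of $\beta_0$.
\end{itemize}
For $\alpha=(\theta_1,\dots,\theta_q)$ these tubes are of types (a) and (b) respectively. We obtain a new quasi-hyperbolic map $G:X\to X$, with a $q$-framing, where $\dim X=r+55$.

This $X$ is contractible. Indeed, it is homotopy equivalent to $K_r$, where $K_i$ is $\Tb^i$ with $\Tb^{j-1}\times D^2$ attached along $\Tb^j\times\{0\}$ for each $j\le i$. Shrinking the last $D^2$ to a boundary point is a deformation retraction of $K_i$ onto $K_{i-1}$, and $K_0$ is a point.

\para{Step 3 (Making the map injective):}
Call a smooth map $S$ between manifolds of equal dimension \emph{liftable} if the map $S\times0$, with $0$ the zero map of $\Rb^{106}$, is on every compact set a $C^1$-limit of embeddings. A composition of liftable maps is liftable.

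Suppose that the domain of $S$ is contractible, and that $(S,e)$ is an injective immersion for some map $e$ to $\Rb^{106}$. Then $S$ is liftable. Indeed, the normal bundle of $(S,e)$ is trivial, so over a compact set $(S,e)$ extends to an embedding $E(x,w)$ defined for small $w\in\Rb^{106}$. If $m_t(x,w)=(x,tw)$, then $m_t\circ E\circ m_t\to S\times0$ as $t\to0$.

We claim that $G$ is liftable. Divide $\theta_1,\dots,\theta_r$ into consecutive blocks: the $q$ blocks of length $53$ that make up $y$, and singletons. List the groups of coordinates with $x$ first, followed by the blocks in order of decreasing index. On the $j$-th handle read $z$ in place of $\theta_j$. By \eqref{eq:collar}, the new value of a group under $G_0$ depends only on the old values of that group and of later groups. Hence $G_0$ is a composition of maps, each of which updates one group and leaves all other coordinates unchanged.

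These maps and $\omega$ are defined on a contractible manifold $X(\delta_0)$, and for small $\delta$ the successive images of $X(\delta)$ stay in it. It remains to give $e$ for each of them.
\begin{itemize}
\item For the update of $x$, take $e=x$.
\item For $\omega$, take $e=(\rho^2,v)$.
\item For a block $J$, take $e=(\rho_ie^{2\pi\sqrt{-1}\,\theta_i})_{i\in J}$. Here $\rho_i=\rho$ on $X_0$ and on the $i$-th handle, and $\rho_i$ is smooth and positive on the other handles.
\end{itemize}
In each case the coordinates that were changed can be recovered smoothly from $e$ and the image point. This proves the claim.

\para{Step 4 (Passing to Euclidean space):}
By a theorem of Stallings \cite{St}, a product of two contractible open manifolds of positive dimension, of total dimension at least $5$, is diffeomorphic to Euclidean space. So $X\times\Rb^{106}\times\Rb\cong\Rb^m$. Let $\hat G=G\times0\times0$. Let $N$ be the product of a small tubular neighborhood of $Y\times\Tb^r$ in $X$, the open unit ball of $\Rb^{106}$, and $(0,1)$. After rescaling, the closures of $N$ and of $\hat G(\Rb^m)$ lie in the interior of the unit ball $B^m$.

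By Step 3 there is an embedding $g:B^m\to\Int B^m$, as $C^1$-close to $\hat G$ as we like, that multiplies the last factor $\Rb$ by a small positive constant. By precomposing with a reflection of $\Rb^{106}$ if needed, we make it preserve orientation. It is quasi-hyperbolic and has a $q$-framing. We have $g(N)\subset N$ and $N\cap\Lambda(g)=\emptyset$. Near $\overline N$ the map $\hat G$ is a submersion onto $Y\times\Tb^r$ followed by an expanding map. The cone criterion for hyperbolicity therefore shows that $E^s(g)$ is a subbundle of rank $m-k=144$ on $N$.

By the disc theorem \cite{P}, the embedding $2g$ extends to a diffeomorphism of $\Rb^m$ that is isotopic to the identity with support in the open ball of radius $2$. Half of this diffeomorphism extends $g$ and satisfies (1) and (2).

Finally, $(\Rb^m\ssm\Lambda(g))/g$ is $S^{m-1}\times S^1$. A path in $N$ from a point to its image projects to a loop that generates the fundamental group. After a small perturbation this loop is ambient isotopic to a circle $\{\mathrm{pt}\}\times S^1$. Lift the isotopy to $\Rb^m\ssm\Lambda(g)$, cut it off near $\Lambda(g)$, and conjugate $g$ by it. This preserves (1) and (2) and achieves (3). \qed

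\section{Removing tangencies}

\subsection{Convex integration}\label{subsec:convex}

We use the basic lemma of convex integration; see \cite[\S2.4.1]{Gr}, or \cite{DMN} for a detailed treatment.

\begin{lemma}\label{lem:loops}
Let $N$ be a manifold and $E$ a finite-dimensional vector space. Let $\mathcal R\subset N\times E$ be an open set whose fibres $\mathcal R_x$ are connected and have $0$ in their convex hulls. Suppose that $\mathcal R$ contains the graph of a compactly supported smooth map. Then there is a compactly supported smooth map $\gamma:N\times\Tb\to E$ with $\gamma(x,t)\in\mathcal R_x$ and $\int_0^1\gamma(x,t)\,dt=0$.
\end{lemma}

Let $\Omega$ be a compact $n$-manifold, with a collar coordinate $\rho$ near its boundary. An automorphism of $T\Omega$ is \emph{admissible} if it is homotopic to the identity through automorphisms that preserve $T\partial\Omega$. By homotopy lifting, two monomorphisms of a bundle into $T\Omega$ differ by an admissible automorphism if they are homotopic through monomorphisms that are tangent to $\partial\Omega$ along $\partial\Omega$. This also holds for monomorphisms defined only over a compact submanifold, since the homotopy can be cut off.

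\begin{proposition}\label{prop:convex}
Let $P$ and $Q$ be fields on $\Omega$ such that $\dim P_x+\dim Q_x<n$ whenever $P_x\ne0$. Suppose that near $\partial\Omega$ either $P$ is identically zero, or $Q_x\not\subset\ker d\rho$ for all $x$. Suppose also that $AP\cap Q=0$ for some admissible $A$.

Then there is a diffeomorphism $\Psi$ of $\Omega$, isotopic to the identity and as $C^0$-close to it as desired, with $\Psi_*P\cap Q=0$. If $P=0$ near $\partial\Omega$, the isotopy can be supported in the interior.
\end{proposition}

\begin{proof}
We may assume that $A$ and its homotopy are smooth and preserve $\ker d\rho$ on a thin collar. By cutting off the homotopy we write $A=A'A''$. Here $A'$ is supported in the collar and preserves $\ker d\rho$, and $A''$ is supported in the interior; the same is true of their homotopies to the identity. If $P=0$ on the collar, we discard $A'$.

Subdividing the homotopies and using a partition of unity, we factor $A'$ and $A''$ into automorphisms close to the identity, each supported in a chart. For $A'$ we use charts in the collar that have $\rho$ as a coordinate. Changing one column at a time then gives
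\[
A=S_l\cdots S_1,\qquad S_i=I+a_i\otimes d\xi_i,\qquad d\xi_i(a_i)>-1,
\]
where $\xi_i$ is a coordinate of a chart and $a_i$ has compact support in that chart. The factors of $A'$ stand on the left and preserve $\ker d\rho$.

By induction on $l$, it suffices to find $\Psi$, close to the identity, with $\Psi_*P\cap Q'=0$, where $Q'=(S_l\cdots S_2)^{-1}Q$. The dimension inequality passes from $P$ to $\Psi_*P$ by semicontinuity and compactness.

Write $\xi=\xi_1$. Let $E=\ker d\rho$ if $S_1$ is a factor of $A'$ and $\xi\neq\rho$, and let $E=\Rb^n$ otherwise. In the chart put
\[
\mathcal R_x=\{b\in E: d\xi(b)>-1,\ (I+b\otimes d\xi)P_x\cap Q'_x=0\}.
\]
The set $\mathcal R$ is open and contains the graph of $a_1$. If $P_x\subset\ker d\xi$, then $\mathcal R_x$ is the whole half-space $d\xi(b)>-1$. Otherwise write $P_x=P_0\oplus\Rb w$, with $P_0\subset\ker d\xi$ and $d\xi(w)=1$. Then $P_0\cap Q'_x=0$, and a point $b$ of the half-space is excluded exactly when $w+b\in P_0+Q'_x$. This subspace has codimension at least $2$ in $\Rb^n$. When $E=\ker d\rho$ it is not contained in $E$, because $Q'_x$ is not. So $\mathcal R_x$ is the half-space minus an affine subspace of codimension at least $2$ in $E$, and Lemma \ref{lem:loops} applies. Put
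\[
\Psi(x)=x+\frac1M\int_0^{M\xi(x)}\gamma(x,t)\,dt .
\]
As $M\to\infty$ we have $\Psi\to\mathrm{id}$ uniformly, and
\[
D\Psi=I+\gamma(x,M\xi(x))\otimes d\xi+O(1/M).
\]
Hence $\Psi_*P\cap Q'=0$ for large $M$.

For $0\le t\le1$, the map $(1-t)\,\mathrm{id}+t\Psi$ has Jacobian $1+t\,d\xi(\gamma)+O(1/M)>0$. It preserves $\Omega$ and $\partial\Omega$: in a collar chart, either it preserves $\rho$, or $\xi=\rho$ and it fixes the boundary. These maps are thus coverings homotopic to the identity, and so they are diffeomorphisms.
\end{proof}

\subsection{Regluing}\label{subsec:reglue}

Let $f$ be a diffeomorphism of a manifold, possibly with boundary. Let $\Lambda$ be an \emph{attractor}, that is, $\Lambda=\bigcap_{i\geq 0} f^i(K)$ for a compact $K$ with $f(K)\subset\Int K$. If $\mathcal B$ is its basin, then the \emph{orbit space} $\Omega=(\mathcal B\ssm\Lambda)/f$ is a compact manifold, and $E^s$ and $E^u$ descend to it.

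Let $\Psi$ be a diffeomorphism of $\Omega$ isotopic to the identity. Lift the isotopy to $\mathcal B\ssm\Lambda$ and cut off its generating vector field near $\Lambda$. This gives a diffeomorphism $\Theta$ of $\mathcal B$ that is the identity near $\Lambda$ and covers $\Psi$ outside a small neighborhood of $\Lambda$. To \emph{reglue $f$ by $\Psi$} is to replace $f$ on $\mathcal B$ by $\Theta^{-1}f\Theta$.

Regluing changes $f$ only on a compact subset of $\mathcal B\ssm\Lambda$, which can be taken as close to $\Lambda$ as we like. At points that have not yet come near $\Lambda$, it leaves $E^u$ unchanged and replaces $E^s$ by $\Psi^*E^s$. So if $\Psi_*E^u\cap E^s=0$, the reglued map has no nonzero bounded orbit of vectors over $\mathcal B\ssm\Lambda$.

For a diffeomorphism, a framing is the same as a frame field that avoids $E^s$ in the vertical tangent bundle of the mapping torus. By means of the suspension flow, a framing defined near an attractor extends over the whole basin. This remains true if a fixed point is deleted from both. The mapping torus of $\mathcal B\ssm\Lambda$ is $\Omega\times\Rb$, so a framing $U$ restricts to a frame field $\bar U$ on $\Omega=\Omega\times\{0\}$. Regluing cuts the mapping torus along this hypersurface and glues it back by $\Psi$.

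\section{Constructing the diffeomorphism $F$}\label{sec:ball}

With $s$ as in Proposition \ref{prop:plug}, put
\[
\ell=s+3,\qquad q=2s+6,\qquad N=3s+8=440 .
\]
Let $n=2j$, where $j$ is a positive multiple of $2^N$. Then $\Rb^j$ is a module over the Clifford algebra on $N$ generators. So there are anticommuting orthogonal complex structures $J_1,\dots,J_N$ on $\Rb^j$. For $y\neq0$ the vectors $y,J_1y,\dots,J_Ny$ are nonzero and mutually orthogonal.

We view $B^n$ as $\Hb\cup\{\infty\}$, where $\Hb=\Rb^{n-1}\times[0,\infty)$. We will modify the diffeomorphism $x\mapsto x/2$, first in $\Hb$ and then near $\infty$.

\subsection{A twisted attractor in the half-space}

\para{Step 1 (An attractor on the boundary):}
Take $g$ and $g_t$ on $\Rb^{n-1}$ from Proposition \ref{prop:plug}. Let $\chi$ be a smooth function that is $0$ on $[0,1]$ and $1$ on $[2,\infty)$, and put
\[
f_0(x',x_n)=(g_{\chi(x_n)}(x'),\,x_n/2).
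\]
This diffeomorphism of $\Hb$ equals $x/2$ outside a compact set. It is quasi-hyperbolic, with attractor $\Lambda_0=\Lambda(g)\times\{0\}$, and it has an $\ell$-framing $U$ tangent to $\partial\Hb$. For small $x_n$ we have
\begin{equation}\label{eq:product}
E^s=E^s(g)\oplus\Rb\,\partial/\partial x_n .
\end{equation}
So there is a round open cone $C\subset\Hb$ about a boundary ray on which, far from the origin, $E^s$ is a subbundle of rank $s+1$.

\para{Step 2 (Two saddles):}
Far from the origin, $f_0$ is the time-one map of a radial vector field. In a small ball far out in $C\ssm\partial\Hb$, alter this vector field by creating a cancelling pair of critical points \cite[Lemma 8.2]{Mi}. The new field is gradient-like. It has zeros $p$ and $p'$, whose unstable manifolds have dimensions $j$ and $j+1$, and it has a single orbit from $p'$ to $p$. Let $f$ be the corresponding modification of $f_0$. We may assume that
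\[
f(x,y)=(x/2,2y)\ \text{ near } p,\qquad f(x,w,y)=(x/2,2w,2y)\ \text{ near } p',
\]
in coordinates on $\Rb^j\times\Rb^j$ and on $\Rb^{j-1}\times\Rb^\ell\times\Rb^{j+1-\ell}$ respectively.

A vector tangent to the connecting orbit has a bounded orbit, so we lower the unstable dimension at $p'$. Take $h$ and $h_t$ on $\Rb^{j+1-\ell}$ from Proposition \ref{prop:plug}, rescaled so that $h_t(y)=y/2$ outside a very small ball. Near $p'$ replace $f$ by
\[
(x,w,y)\mapsto\big(x/2,\ 2w,\ h_{\eta(x,w)}^{-1}(y)\big),
\]
where $\eta$ is $0$ near the origin and $1$ outside a very small ball. An orbit that has left the chart never returns to the altered region, since the flow is gradient-like. The point $p'$ is thereby replaced by the set $R=\{0\}\times\{0\}\times\Lambda(h)$, over which $Df$ has no nonzero bounded orbit. Its unstable set $W^u(R)$ is the $(j+1)$-manifold that continues $\{x=0\}$.

We now have three nested attractors:
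\[
\Lambda_0\ \subset\ \Lambda_1=\Lambda_0\cup W^u(p)\ \subset\ \Lambda_2=\Lambda_1\cup W^u(R).
\]
The basin of $\Lambda_2$ is $\Hb$. The orbits in $W^u(p)\ssm\{p\}$ and in $W^u(R)\ssm(R\cup W^s(p))$ leave the small ball radially, inside $C$.

\para{Step 3 (The Clifford twist at $p$):}
Let $\Omega_0$ be the orbit space of $\Lambda_0$. Let $\Sigma_0\cong S^{j-1}\times S^1$ be the image of $W^u(p)\ssm\{p\}$, which lies in the interior of $\Omega_0$. At the points $(x,y)$ near $p$ with $y\ne0$, put
\begin{equation}\label{eq:twist}
P=\spn(J_1y,\dots,J_\ell y)\times\Rb^j .
\end{equation}
This distribution is $f$-invariant, and it contains $E^u$ along $W^u(p)$. It gives a field $P$ on $\Omega_0$ that has rank $j+\ell$ on $\Sigma_0$ and is zero elsewhere. Let $Q=E^s\oplus\spn\bar U$.

Over the image of $C$, which is homotopy equivalent to a circle and contains $\Sigma_0$, the field $Q$ is a bundle of rank $s+1+\ell$. So $Q|_{\Sigma_0}$ embeds in a trivial bundle of rank $s+2+\ell=N-\ell$. For this bundle take the span of the vectors $(J_iy,0)$ with $\ell<i\le N$, which avoids $P$. The resulting monomorphism is homotopic to the inclusion of $Q$, because $\dim\Sigma_0=j<n-\operatorname{rank}Q$. Hence $AP\cap Q=0$ for some admissible $A$.

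Apply Proposition \ref{prop:convex} and reglue, keeping the same notation. Then $P\cap Q=0$. In particular $f$ is quasi-hyperbolic on the basin of $\Lambda_1$.

Near $p$, consider the frame
\begin{equation}\label{eq:clifford}
U_p(x,y)=\big((J_iy,\,J_ix)\big)_{1\le i\le\ell}.
\end{equation}
It avoids $E^s$ on a punctured neighborhood of $p$. For $y=0$ this holds because $E^s=\Rb^j\times0$. For $y\ne0$ the frame lies in the invariant distribution \eqref{eq:twist}, and the forward orbit passes close to a fundamental domain of $W^u(p)\ssm\{p\}$, where that distribution avoids $E^s$. The same reasoning applies to the linear homotopy from $Df\circ U_p$ to $U_p\circ f$.

Since $P\cap Q=0$, the linear interpolation between $\bar U_p$ and $\bar U$ avoids $E^s$ over $\Sigma_0$. In the mapping torus, use $U_p$ before the cut, use $U$ after it, and insert this interpolation between them. By \S\ref{subsec:reglue} we obtain an $\ell$-framing, again called $U$, on the basin of $\Lambda_1$ with $p$ deleted. It equals $U_p$ near $p$.

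\para{Step 4 (The second saddle):}
Let $\Omega_1$ be the orbit space of $\Lambda_1$, and let $\Sigma_1\cong S^j\times S^1$ be the image of $W^u(R)\ssm R$. Let $P=E^u$. This vanishes off $\Sigma_1$, and it is a field by Lemma \ref{lem:uniform} applied to $f^{-1}$ near $R$. Let $Q=E^s\oplus\spn\bar U$.

Along the circle in which $\Sigma_1$ meets $W^s(p)$, the field $Q$ has rank $j+\ell$. On the rest of $\Sigma_1$ it is a bundle of rank $s+1+\ell$, provided that the regluing map of Step 3 was $C^0$-close to the identity.

The $x$-directions at $p'$ and the $q$-framing of $h$ span a subbundle $\Gamma$ over $\Sigma_1$, of rank $j-1+q$, with $P\cap\Gamma=0$. So $\dim P\le a$, where $a=j+1-q$ is the rank of $\Gamma^\perp$. Our constants satisfy
\[
a<n-(j+\ell),\qquad n-(s+1+\ell)-a=j+1=\dim\Sigma_1 .
\]
The first relation gives $\dim P+\dim Q<n$ on $\Sigma_1$. It also gives a monomorphism $\Gamma^\perp\to T\Omega_1$ that avoids $Q$ along the circle, and hence near it. By the second relation, this extends over $\Sigma_1$ while avoiding $Q$. The extension is homotopic to the inclusion, since $j+1<n-a$. So some admissible automorphism makes $\Gamma^\perp$ avoid $Q$. Precompose it with one that fixes $\Gamma^\perp$ and multiplies $\Gamma$ by a small positive number, thus pushing $P$ towards $\Gamma^\perp$. The composition $A$ satisfies $AP\cap Q=0$.

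Apply Proposition \ref{prop:convex} and reglue. Then $P\cap Q=0$, and $f$ is quasi-hyperbolic on all of $\Hb$. The $\ell$ vectors $\partial/\partial w_i$ near $R$ lie in $E^u$, so they give a framing over $W^u(R)$ with values in $P$. We join it to $U$ by linear interpolation, as in Step 3.

All the changes in Steps 2--4 are supported in a compact subset of $\Hb\ssm\partial\Hb$. We have proved the following.

\begin{proposition}\label{prop:twisted}
The diffeomorphism $f$ of $\Hb$ is quasi-hyperbolic, and it equals $f_0$ outside a compact subset of $\Hb\ssm\partial\Hb$. Over $\Hb\ssm\{p\}$ it has an $\ell$-framing that is tangent to $\partial\Hb$ and is given by \eqref{eq:clifford} near $p$.
\end{proposition}

\subsection{Closing up the ball}

Extend $f$ to $B^n$. Near $\infty$, in a suitably rescaled coordinate $x/|x|^2$, replace it by $f_0^{-1}$. Call the result $F_0$. Its derivative has no nonzero bounded orbit over the attractor $\Lambda_2$, or over the repeller near $\infty$. All other orbits are parametrized by
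\[
\Omega=S_+\times S^1,
\]
where $S_+\subset\Hb$ is a closed hemisphere separating the attractor from the repeller. On $\Omega$ put $Q=E^s$ and $P=E^u$. The framings of $f$ and $f_0$ give $\ell$-frame fields $U^+$ avoiding $Q$ and $U^-$ avoiding $P$.

Cover $S_+$ by the relative interiors of two closed half-discs $S_1$ and $S_2$, each the complement of a small neighborhood of a boundary point. The field $Q$ is a bundle of rank $s+1$ near some circle $\{\mathrm{pt}\}\times S^1\subset\partial\Omega$, and the same is true of $P$. Move the pairs $(Q,U^+)$ and $(P,U^-)$ by isotopies of $S_+$, which we absorb into the final regluing. We may then assume that $Q$ is a bundle of rank $s+1$ near $S_2\times S^1$, and that $P$ is one near $S_1\times S^1$. Consequently
\begin{equation}\label{eq:dim}
\dim P+\dim Q\le(s+1)+(n-\ell)<n\quad\text{on }\Omega .
\end{equation}
In the remaining steps, all frame fields and homotopies are tangent to the boundary along the boundary.

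\para{Step 5 (Making the frames independent):}

\begin{lemma}\label{lem:independent}
After $F_0$ is replaced by a power, $U^+$ and $U^-$ are homotopic to frame fields $V^+$ and $V^-$ that together form a $2\ell$-frame at each point of $\Omega$.
\end{lemma}

\begin{proof}
By the disc theorem, we can identify $B^n$ with the unit ball of $\Rb^j\times\Rb^j$ by a diffeomorphism that is given near $p$ by the coordinates $(x,y)$. The vector fields $(J_ix,J_iy)$ are tangent to the boundary and are independent away from $p$. Let $V^+$ consist of those with $1\le i\le\ell$, and let $V^-$ consist of those with $\ell<i\le2\ell$.

Near $p$ we have $U_p=\sigma V^+$, where $\sigma$ exchanges the two factors $\Rb^j$. As $j$ is even, $\sigma\in\mathrm{SO}(n)$. So the framing of $f$ is homotopic to $V^+$ on a small sphere about $p$. The space $\Hb\ssm\{p\}$ deformation retracts onto the union of that sphere, the contractible set $\partial\Hb$, and an arc joining them. Hence the two frame fields are homotopic on $\Hb\ssm\{p\}$, and in particular $U^+\simeq V^+$ on $S_+$. Also $U^-\simeq V^-$ on $S_+$, since both extend over the half-ball about $\infty$.

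Thus, up to homotopy, $U^\pm$ is a loop based at $V^\pm$ in the space of frame fields on $S_+$. Restriction to $\partial S_+$ shows that the fundamental group of this space is an extension of subquotients of $\pi_n(V_{n,\ell})$ and $\pi_{n-1}(V_{n-1,\ell})$. These groups are finite. Indeed, by Serre's computation for spheres \cite{Se}, the rational homotopy of $V_{m,\ell}$ vanishes in all degrees from $m$ to $2(m-\ell)-2$. Replacing $F_0$ by a power replaces $\Omega$ by a cyclic cover, and it replaces each loop by the same power. A suitable power therefore makes both loops null-homotopic.
\end{proof}

\para{Step 6 (The normal direction):}
Along $\partial\Omega$, both $P$ and $Q$ contain a vector transverse to the boundary. We tilt these vectors.

By \eqref{eq:product}, near $\partial\Omega$ we can write $Q=Q_0\oplus\Rb\nu$, where $\nu$ is a vector field. Here $Q_0=Q\cap\ker\lambda$ for a $1$-form $\lambda$ that satisfies $\lambda(\nu)=1$ and annihilates $T\partial\Omega$. Let $u$ be the first vector of $U^+$. After a small perturbation, $\lambda(u)=0$ near $\partial\Omega$. Let $\vartheta:\Omega\to[0,\pi/2]$ equal $\pi/2$ on $\partial\Omega$ and be supported in a thin collar. Put
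\[
Q^t=Q_0\oplus\Rb\big(\cos(t\vartheta)\,\nu+\sin(t\vartheta)\,u\big),\qquad 0\le t\le1,
\]
with $Q^t=Q$ off the collar. For $t<1$ this is the image of $Q$ under the admissible automorphism $I+\tan(t\vartheta)\,u\otimes\lambda$. The field $Q^1$ is tangent to the boundary along the boundary, and it is avoided by the other $\ell-1$ vectors of $U^+$.

Define $P^t$ in the same way, and discard the first vectors of $U^\pm$ and $V^\pm$. If $AP^1\cap Q^1=0$, then by compactness $AP^t\cap Q^t=0$ for some $t<1$. So it suffices to find an admissible $A$ for the pair $(P^1,Q^1)$.

\para{Step 7 (The last regluing):}
By Lemma \ref{lem:independent} there is an admissible $A^+$ with $A^+U^+=V^+$. Then $V^+$ avoids $A^+Q^1$ everywhere.

Near $S_2\times S^1$, the field $A^+Q^1$ is a bundle of rank $s+1$. This region, and its intersection with $\partial\Omega$, both deformation retract onto one circle. So the bundle embeds in the trivial bundle $\spn V^-$, which has rank $\ell-1=s+2$. This embedding is homotopic to the inclusion through monomorphisms that avoid $\spn V^+$. Lift the homotopy to automorphisms that fix $V^+$, and cut it off. After changing $A^+$ accordingly, we have
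\[
A^+Q^1\cap\spn V^+=0\ \text{ on }\Omega,\qquad A^+Q^1\subset\spn V^-\ \text{ on }S_2\times S^1 .
\]
In the same way there is an admissible $A^-$ with
\[
A^-P^1\cap\spn V^-=0\ \text{ on }\Omega,\qquad A^-P^1\subset\spn V^+\ \text{ on }S_1\times S^1 .
\]
Hence $A^-P^1\cap A^+Q^1=0$ on all of $\Omega$.

By Step 6, some admissible $A$ satisfies $AP\cap Q=0$. We also have \eqref{eq:dim}, and $Q\not\subset\ker d\rho$ near $\partial\Omega$ because $\nu\in Q$. Proposition \ref{prop:convex} now gives $\Psi$ with $\Psi_*P\cap Q=0$. Let $F$ be the result of regluing $F_0$ by $\Psi$.

\subsection{Properties of $F$}

\para{Proof of Property 1 of Theorem \ref{theorem:dummy}:}\label{theorem:dummy-par}
An orbit of $F$ lies in the attractor, or lies in the repeller, or represents a point of $\Omega$. In the first two cases it carries no nonzero bounded orbit of vectors, by Proposition \ref{prop:twisted} and Step 1. In the third case it carries none because $E^u\cap E^s=0$ by Step 7.

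\para{Proof of Property 2:}
By Property 1, Lemma \ref{lem:uniform} applies with $K=B^n$, which we regard as a convex subset of $\Rb^n$. Let $F'$ be a diffeomorphism that is $C^1$-close or equal to $F$. Let $x\ne y$, and put $d_i=F'^i(y)-F'^i(x)$ and $\delta=\sup_i|d_i|$. After shifting the index we may assume that $|d_0|>\frac34\delta$. Let $v_{-M},\dots,v_M$ be the $DF'$-orbit over the orbit of $x$ with $v_{-M}=d_{-M}$. By Taylor's formula, $v_i=d_i+O(\delta^2)$, with a constant that depends only on $F'$. Lemma \ref{lem:uniform}(1) gives
\[
\tfrac34\delta\le\tfrac12\delta+O(\delta^2).
\]
So $\delta$ is bounded below by a positive constant independent of $x$ and $y$, and $F'$ is expansive.

\para{Proof of Property 3:}
The interior point $p$ is fixed by $F$. By Brouwer's theorem, the map $g$ of Step 1 has a fixed point. That point lies in $\Lambda_0\subset\partial B^n$, where $F$ is a power of $g$, so it is a second fixed point of $F$. This completes the proof of Theorem \ref{thm:main}. \qed

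\makeatletter\def\@currentlabel{1.1}\label{theorem:dummy}\makeatother

\begin{thebibliography}{DMN}
\small

\bibitem[Br]{Br} B.~F.~Bryant, \textit{Expansive self-homeomorphisms of a compact metric space}, Amer.\ Math.\ Monthly \textbf{69} (1962), 386--391.

\bibitem[DMN]{DMN} F.~van Doorn, P.~Massot, O.~Nash, \textit{Formalising the $h$-principle and sphere eversion}, Proceedings of CPP 2023, ACM, 2023.

\bibitem[FL]{FL} B.~Farb, E.~Looijenga, \textit{Entropy-minimizing diffeomorphisms of pseudo-Anosov type on K3 surfaces}, arXiv:2507.13139.

\bibitem[FR]{FR} J.~Franks, C.~Robinson, \textit{A quasi-Anosov diffeomorphism that is not Anosov}, Trans.\ Amer.\ Math.\ Soc.\ \textbf{223} (1976), 267--278.

\bibitem[FRH]{FRH} T.~Fisher, M.~A.~Rodriguez Hertz, \textit{Quasi-Anosov diffeomorphisms of 3-manifolds}, arXiv:0709.0072.

\bibitem[Go]{Go} W.~H.~Gottschalk, \textit{Minimal sets: an introduction to topological dynamics}, Bull.\ Amer.\ Math.\ Soc.\ \textbf{64} (1958), 336--351.

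\bibitem[Gr]{Gr} M.~Gromov, \textit{Partial Differential Relations}, Springer, 1986.

\bibitem[H]{H} K.~Hiraide, \textit{Expansive homeomorphisms of compact surfaces are pseudo-Anosov}, Osaka J.\ Math.\ \textbf{27} (1990), 117--162.

\bibitem[JU]{JU} J.~F.~Jakobsen, W.~R.~Utz, \textit{The non-existence of expansive homeomorphisms on a closed 2-cell}, Pacific J.\ Math.\ \textbf{10} (1960), 1319--1321.

\bibitem[K]{K} D.~Kim, \textit{Expensive homeomorphism of convex bodies} [sic], arXiv:2501.02259.

\bibitem[L]{L} J.~Lewowicz, \textit{Expansive homeomorphisms of surfaces}, Bol.\ Soc.\ Brasil.\ Mat.\ \textbf{20} (1989), 113--133.

\bibitem[Ma]{Ma} R.~Ma\~n\'e, \textit{Expansive diffeomorphisms}, in Dynamical Systems, Warwick 1974, Lecture Notes in Math.\ \textbf{468}, Springer, 1975, 162--174.

\bibitem[Mi]{Mi} J.~Milnor, \textit{Lectures on the $h$-Cobordism Theorem}, Princeton Univ.\ Press, 1965.

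\bibitem[P]{P} R.~Palais, \textit{Extending diffeomorphisms}, Proc.\ Amer.\ Math.\ Soc.\ \textbf{11} (1960), 274--277.

\bibitem[RS]{RS} D.~Ruelle, D.~Sullivan, \textit{Currents, flows and diffeomorphisms}, Topology \textbf{14} (1975), 319--327.

\bibitem[Se]{Se} J.-P.~Serre, \textit{Homologie singuli\`ere des espaces fibr\'es}, Ann.\ of Math.\ \textbf{54} (1951), 425--505.

\bibitem[Sm]{Sm} S.~Smale, \textit{Differentiable dynamical systems}, Bull.\ Amer.\ Math.\ Soc.\ \textbf{73} (1967), 747--817.

\bibitem[SS]{SS} R.~J.~Sacker, G.~R.~Sell, \textit{Existence of dichotomies and invariant splittings for linear differential systems I}, J.\ Differential Equations \textbf{15} (1974), 429--458.

\bibitem[St]{St} J.~Stallings, \textit{The piecewise-linear structure of Euclidean space}, Proc.\ Cambridge Philos.\ Soc.\ \textbf{58} (1962), 481--488.

\end{thebibliography}
\end{document}
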